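\documentclass[draftcls,onecolumn,12pt]{IEEEtran}
\usepackage{cite,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\Ex}{\mathsf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Absolutely Continuous Spectrum and Information Dimension of Ergodic Jacobi Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much randomness the coefficients of an ergodic Jacobi matrix can carry when a given fraction $\kappa$ of its states is absolutely continuous. Randomness is measured by the information dimension rate, that is, by the number of real degrees of freedom per site. We prove that this number is at most $2(1-\kappa)$, with no assumption on the shape of the spectrum or on the size of the generalized eigenfunctions. In particular, purely absolutely continuous spectrum forces dimension zero. This consequence of the Kotani--Last conjecture is therefore true, although the conjecture itself is false. We then show that the bound is attained for every $\kappa$.
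\end{abstract}

\section{Introduction}

A stationary sequence whose power spectral density vanishes on a fraction $\kappa$ of the frequencies is restricted in two ways. If $\kappa>0$, then its past determines its future \cite{doob}. Moreover, its information dimension rate is at most $1-\kappa$, with equality for Gaussian sequences \cite{gk}. (The information dimension rate is the entropy rate of the sequence quantized with step $1/m$, divided by $\log m$, in the limit of large $m$.) The second statement does not follow from the first: a Gaussian sequence whose spectral density is positive but has a non-integrable logarithm is deterministic and has full dimension.

For ergodic Schr\"odinger operators and Jacobi matrices, absolutely continuous (a.c.) spectrum is the nonlinear counterpart of a vanishing spectral density. Kotani \cite{kotani84} proved the analogue of the first statement, namely that a.c.\ spectrum forces the coefficients to be deterministic. The discrete versions are due to Simon \cite{simon83} and Minami \cite{minami}, and Remling \cite{remling} obtained a version without ergodicity. More is known under additional hypotheses. Finitely-valued potentials with a.c.\ spectrum are periodic \cite{kotani89}, and reflectionless Jacobi matrices with homogeneous spectrum are almost periodic \cite{sy}.

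The Kotani--Last conjecture asserted that a.c.\ spectrum always forces almost periodicity, and hence dimension zero. It was disproved by Avila \cite{avila}, and Volberg and Yuditskii \cite{vy} gave counterexamples with purely a.c.\ spectrum. This left open the problem of how complex the coefficients of an operator with a.c.\ spectrum can be. We are not aware of any earlier result that excludes the maximal dimension, two per site, even when the spectrum is purely a.c.

Here we settle this problem with complexity measured by the information dimension rate. If a fraction $\kappa$ of the states is a.c., then the largest possible dimension is exactly $2(1-\kappa)$. For the upper bound, we add noise of size $N^{-1/2}$ to a block of $N$ sites and estimate the entropy of the result in spectral coordinates. The relation between these coordinates and phase-space volume is familiar from random matrix theory \cite{de} and from the thermodynamics of the Toda lattice \cite{spohn,gm}. The main difficulty is that generalized eigenfunctions can be unbounded on the a.c.\ spectrum \cite{avila}, so the operator may be very sensitive to noise. We show that the sensitive directions form a negligible fraction of all directions, and we shape the noise to avoid them.

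Section~\ref{sec:model} introduces the model. Section~\ref{sec:bound} states the upper bound and its consequences, and Section~\ref{sec:scheme} describes operators that attain it. The two theorems are proved in Sections~\ref{sec:proof1} and~\ref{sec:proof2}, and Section~\ref{sec:concl} contains closing remarks.

\section{Model and Definitions}
\label{sec:model}

Let $\{(a_n,b_n),\,n\in\Z\}$ be a stationary ergodic process with values in a compact subset of $(0,\infty)\times\R$. The associated \emph{ergodic Jacobi matrix} acts on $\ell^2(\Z)$ by
\begin{equation}
(J\psi)_n=a_n\psi_{n+1}+a_{n-1}\psi_{n-1}+b_n\psi_n .
\end{equation}
We write $G(z)=(J-z)^{-1}$, and we denote by $J_N$ the restriction of $J$ to $\{1,\dots,N\}$. Let $\mu_n$ be the spectral measure of $J$ at the basis vector $\delta_n$, and let $\rho_n$ be the density of its a.c.\ part. The \emph{fraction of a.c.\ states} is
\begin{equation}
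\kappa(J)\triangleq\Ex\int\rho_0(E)\,dE\in[0,1].
\end{equation}
It is the trace per site of the projection onto the a.c.\ subspace.

The density of states is the measure $k\triangleq\Ex\mu_0$. It has no atoms, and it is the almost sure limit of the empirical eigenvalue distribution of $J_N$. We denote the density of its a.c.\ part by $k'$. The Lyapunov exponent is given by the Thouless formula
\begin{equation}
\gamma(z)=\int\log|z-x|\,dk(x)-\Ex\log a_0\ \ge 0,
\end{equation}
and we put $\cZ\triangleq\{E\in\R:\gamma(E)=0\}$. The function $\frac1{2\pi}\log(1+x^{-2})$ is a symmetric decreasing probability density, so for almost every $E\in\cZ$
\begin{equation}
\frac{\gamma(E+it)}{\pi t}=\frac1{2\pi t}\int\log\Big(1+\frac{t^2}{(E-x)^2}\Big)dk(x)\longrightarrow k'(E),\qquad t\downarrow0. \label{eq:normal}
\end{equation}

Let $\mu_+$ be the spectral measure at $\delta_1$ of the restriction of $J$ to $\{1,2,\dots\}$, and let $m_+(z)=\int(x-z)^{-1}d\mu_+(x)$. We use the Ishii--Pastur--Kotani theorem in the following form \cite{kotani84,simon83,minami}, \cite[Ch.~5]{teschl}. Almost surely, $\rho_0=0$ almost everywhere outside $\cZ$. Furthermore,
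\begin{equation}
\Ex\big[1/\im m_+(E+i0)\big]<\infty\qquad\text{for almost every }E\in\cZ. \label{eq:kotani}
\end{equation}
In particular, $\mu_+$ almost surely has a positive density almost everywhere on $\cZ$. We also need the following result of Kotani \cite{kotani97} (see also \cite{damanik}).

\begin{lemma}\label{lem:dos}
For almost every $E\in\cZ$ we have $\Ex\rho_0(E)=k'(E)$. Hence $\kappa(J)=\int_{\cZ}k'(E)\,dE$.
\end{lemma}
\begin{proof}
The argument is recalled, for Jacobi matrices, in Appendix~\ref{app:dos}.
\end{proof}

Finally, let $H_m$ be the entropy rate of the finitely-valued process $\{(\lfloor ma_n\rfloor,\lfloor mb_n\rfloor)\}$. Following \cite{gk}, the upper and lower \emph{information dimension rates} are
\begin{equation}
\overline d(J)\triangleq\limsup_{m\to\infty}\frac{H_m}{\log m},\qquad
\underline d(J)\triangleq\liminf_{m\to\infty}\frac{H_m}{\log m}.
\end{equation}
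Both lie in $[0,2]$.

\section{The Dimension Bound}
\label{sec:bound}

If the pairs $(a_n,b_n)$ are independent and identically distributed (i.i.d.) with a bounded density, then the dimension is $2$, and Kotani's theorem gives $\kappa(J)=0$. If they are periodic, then the dimension is $0$ and $\kappa(J)=1$. Our main result states that no operator lies above the segment joining these two cases.

\begin{theorem}\label{th:upper}
Every ergodic Jacobi matrix as in Section~\ref{sec:model} satisfies
\begin{equation}
\overline d(J)\le 2\big(1-\kappa(J)\big). \label{eq:main}
\end{equation}
\end{theorem}
\begin{proof}
See Section~\ref{sec:proof1}.
\end{proof}

The set $\cZ$ may be an arbitrary measurable set, for instance a Cantor set, and the rest of the spectrum may be of any type.

\begin{corollary}\label{cor:pure}
If $J$ almost surely has purely a.c.\ spectrum, then $\overline d(J)=0$.
\end{corollary}

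The bound can also be expressed in terms of the set $\cZ$ and an interval containing the spectrum.

\begin{corollary}\label{cor:arcsine}
If the spectrum of $J$ is contained in $[E_-,E_+]$, then
\begin{equation}
\overline d(J)\le 2-\frac2\pi\int_{\cZ}\frac{dE}{\sqrt{(E-E_-)(E_+-E)}}. \label{eq:arcsine}
\end{equation}
\end{corollary}
\begin{proof}
Let $g$ be the Green function of the complement of $[E_-,E_+]$ with pole at infinity. The function $\gamma-g$ is harmonic there, including at infinity, so $\gamma\ge g$ by the minimum principle. By \eqref{eq:normal}, $k'$ dominates the arcsine density almost everywhere on $\cZ$. Now apply Lemma~\ref{lem:dos} and Theorem~\ref{th:upper}.
\end{proof}

For $[E_-,E_+]=[-2,2]$ and $E=2\cos\omega$, the right-hand side (RHS) of \eqref{eq:arcsine} is twice the fraction of wave numbers $\omega$ that lie outside the a.c.\ spectrum. This is the form of the linear result of \cite{gk}.

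\begin{remark}
These results apply in particular to discrete Schr\"odinger operators, for which $a_n\equiv1$. In that subclass $\overline d(J)\le1$, so \eqref{eq:main} is informative only if $\kappa(J)>1/2$. We do not determine the optimal trade-off within the subclass.
\end{remark}

\section{Operators Attaining the Bound}
\label{sec:scheme}

Fix $\kappa\in(0,1)$ and let $U$ be uniform on $[0,1]$. We call $n$ a \emph{control site} if $\lfloor(n+1)\kappa+U\rfloor>\lfloor n\kappa+U\rfloor$, and a \emph{free site} otherwise. The control sites form a stationary ergodic set of density $\kappa$, and the runs of consecutive free sites have length at most some constant $S$. At a free site $n$ that belongs to a run of length $s$, we set
\begin{equation}
b_n=\Lambda+u_n,\qquad a_n=\Lambda^{s/(s+1)}(1+u_n'). \label{eq:free}
\end{equation}
Here $\Lambda$ is a large constant, and the variables $u_n,u_n'$ are i.i.d., uniform on $[0,1]$, and independent of $U$. The coefficients at the control sites are then chosen to cancel all backscattering in one band.

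\begin{theorem}\label{th:lower}
For sufficiently large $\Lambda$, the coefficients at the control sites can be chosen so that $J$ is an ergodic Jacobi matrix whose spectrum contains $(-2,2)$ and is purely a.c.\ there, and
\begin{equation}
\kappa(J)=\kappa,\qquad \underline d(J)=\overline d(J)=2(1-\kappa).
\end{equation}
\end{theorem}
\begin{proof}
See Section~\ref{sec:proof2}.
\end{proof}

Together with the two cases at the beginning of Section~\ref{sec:bound}, this shows that \eqref{eq:main} is sharp for every $\kappa\in[0,1]$. Each control site produces one a.c.\ state. By Theorem~\ref{th:upper}, no other choice of the control coefficients within our model produces more, however it depends on the past and future free coefficients.

\section{Proof of Theorem \ref{th:upper}}
\label{sec:proof1}

We first construct a Gaussian perturbation of $J_N$ that has almost the entropy of white noise. We then show that almost $\kappa(J)N$ eigenvectors of the perturbed matrix have a first component that is not too small. Finally, we convert this into an entropy bound.

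We may assume that $\kappa(J)>0$. Fix $\delta\in(0,\kappa(J))$. By Lemma~\ref{lem:dos}, there is a compact set $F\subset\cZ$ with $k(F)\ge\kappa(J)-\delta$ on which $k$ is absolutely continuous with a bounded density. Since $\Ex\mu_n(F)=k(F)=\Ex\int_F\rho_n$, each $\mu_n$ is almost surely absolutely continuous on $F$. In this section, $C$ denotes constants that may depend on the law of $J$, on $F$ and on $\delta$, but not on $N$. Lebesgue measure is denoted by $|\cdot|$.

\subsection{The Perturbation}

Let $\cD$ be the space of real symmetric tridiagonal matrices supported on $\{1,\dots,N\}^2$, identified with Euclidean $\R^{2N-1}$. We write $|G|=(G^*G)^{1/2}$, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:shape}
For every large $N$ there are a number $\eta\in[1/(CN),C/N]$ and a symmetric operator $A\ge1$ on $\cD$, depending measurably on $J$, such that
\begin{equation}
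\Ex\log\det A\le\delta N\log N+CN \label{eq:logdet}
\end{equation}
and, for all $D\in\cD$,
\begin{equation}
\int_F\Tr\big(|G(E+i\eta)|\,D\,|G(E+i\eta)|\,D\big)\,dE\le C\log N\,\langle D,AD\rangle. \label{eq:hs}
\end{equation}
\end{lemma}
\begin{proof}
See Appendix~\ref{app:shape}.
\end{proof}

Given $J$, let $D\in\cD$ be a centered Gaussian vector with covariance $A^{-1}/N$. Every entry of $D$ has conditional variance at most $1/N$, and $\Ex[\langle D,AD\rangle\mid J]\le2$. Put $\tilde J=J_N+D$. We denote its off-diagonal entries by $\tilde a_n$, its diagonal entries by $\tilde b_n$, and its eigenvalues by $\lambda_1<\dots<\lambda_N$.

For $\im z\ge0$ define
\begin{equation}
\tilde v(z)\triangleq\log|\det(\tilde J-z-i\eta)|-\sum_{n=1}^{N-1}\log|\tilde a_n|+\log\frac1\eta,
\end{equation}
and define $v$ in the same way from $J_N$. The $(1,N)$ entry of $(\tilde J-z-i\eta)^{-1}$ has modulus $e^{-\tilde v(z)}/\eta$, and it is bounded by $1/\eta$. Hence $\tilde v$, and likewise $v$, is a non-negative harmonic function.

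\subsection{Growth of the Determinant}

\begin{lemma}\label{lem:growth}
The set $F'=\{E\in F:\tilde v(E)\le\log^2N\}$ satisfies $\Ex|F\setminus F'|\to0$ as $N\to\infty$.
\end{lemma}
\begin{proof}
We begin with $v$. Let $P_N$ be the orthonormal polynomial of degree $N$ for $\mu_+$, and let $x_1,\dots,x_N$ be its zeros, which are the eigenvalues of $J_N$. Then
\begin{equation}
v(E)=\log|a_NP_N(E)|+\frac12\sum_{i=1}^N\log\Big(1+\frac{\eta^2}{(E-x_i)^2}\Big)+\log\frac1\eta .
\end{equation}
The middle term is non-negative and has integral $\pi\eta N\le C$ over $\R$. Moreover, $\mu_+\{P_N^2>N\}\le1/N$, and Lebesgue measure on $F$ is almost surely absolutely continuous with respect to $\mu_+$. Hence $F_N=\{E\in F:v(E)\le3\log N\}$ satisfies $\Ex|F\setminus F_N|\to0$.

Let $z=E+i\eta$ and $G=G(z)$. By the Schur complement formula, the compression of $G$ to $\{1,\dots,N\}$ is $(J_N-z-\Sigma)^{-1}$, where $\Sigma$ has rank at most two, $\im\Sigma\ge0$ and $\|\Sigma\|\le C/\eta$. Thus
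\begin{equation}
\det(1+GD)=\frac{\det(\tilde J-z-\Sigma)}{\det(J_N-z-\Sigma)}. \label{eq:pertdet}
\end{equation}
For every self-adjoint $H$, the inverses of $H-z$ and $H-z-\Sigma$ have norm at most $1/\eta$. Deleting $\Sigma$ from either determinant therefore changes the logarithm of its modulus by at most $2\log(1+C/\eta^2)\le C\log N$.

Write $G=|G|^{1/2}W|G|^{1/2}$ with $W$ unitary. The nonzero eigenvalues $\xi$ of $GD$ are those of $W|G|^{1/2}D|G|^{1/2}$. The bound $\log|1+\xi|\le\re\xi+|\xi|^2/2$ and Schur's inequality give Carleman's estimate
\begin{equation}
\log|\det(1+GD)|\le\re\Tr(GD)+\tfrac12\Tr(|G|D|G|D). \label{eq:carleman}
\end{equation}
The first term on the RHS has conditional mean zero. Since $a_n$ is bounded below, we also have $\Ex[\log a_n-\log|\tilde a_n|\mid J]\le C/N$. Combining this with \eqref{eq:hs}, \eqref{eq:pertdet} and \eqref{eq:carleman}, we obtain
\begin{equation}
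\Ex\Big[\int_{F_N}\tilde v(E)\,dE\Bigm|J\Big]\le\int_{F_N}v(E)\,dE+C\log N\le C\log N.
\end{equation}
As $\tilde v\ge0$, the lemma follows from Markov's inequality.
\end{proof}

\subsection{Counting Eigenvalues}

Lemma~\ref{lem:growth} concerns Lebesgue-typical energies. We now pass to the eigenvalues of $\tilde J$.

\begin{lemma}\label{lem:count}
Let $N_{\rm g}$ be the number of indices $i$ with $\tilde v(\lambda_i)\le\log^7N$. Then
\begin{equation}
\liminf_{N\to\infty}\frac{\Ex N_{\rm g}}N\ge k(F).
\end{equation}
\end{lemma}
\begin{proof}
Let $y=N^{-1}\log^3N$, so that $\eta\le y$ for large $N$. For real $E$,
\begin{equation}
\tilde v(E+iy)-\tilde v(E)=\sum_{i=1}^N\phi(E-\lambda_i),\qquad
\phi(x)\triangleq\frac12\log\frac{x^2+(\eta+y)^2}{x^2+\eta^2}. \label{eq:incr}
\end{equation}
We have $0\le\phi(x)\le2y^2/x^2$ and $\int\phi=\pi y$. Let $F''$ be the part of $F'$ on which the sum in \eqref{eq:incr} is at most $\log^4N$. Then $|F'\setminus F''|\le\pi/\log N$.

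If $\lambda_i$ is within distance $y\log N$ of a point $E\in F''$, then by \eqref{eq:incr} and Harnack's inequality
\begin{equation}
\tilde v(\lambda_i)\le\tilde v(\lambda_i+iy)\le2(1+\log^2N)\,\tilde v(E+iy)\le\log^7N .
\end{equation}
For every other eigenvalue, $\int_{F''}\phi(E-\lambda_i)\,dE\le4y/\log N$. We integrate \eqref{eq:incr} over $F''$ and divide by $\pi yN$ to obtain
\begin{equation}
\frac{N_{\rm g}}N\ge\int_{F''}\frac{\tilde v(E+iy)}{\pi yN}\,dE-\frac C{\log N}
\ge\int_{F''}\frac{\tilde v(E+it)}{\pi tN}\,dE-\frac C{\log N},\qquad t\ge y.
\end{equation}
The last step holds because $\tilde v(E+it)/t$ is non-increasing in $t$, by the Poisson representation of non-negative harmonic functions.

Fix $t>0$. By the Thouless formula, $v(E+it)/N\to\gamma(E+it)$ uniformly on $F$, almost surely. The same convergence holds in probability for $\tilde v$. Indeed, $x\mapsto\log|x-E-i(t+\eta)|$ is $(1/t)$-Lipschitz, so the Hoffman--Wielandt inequality gives
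\begin{equation}
\frac{|\tilde v(E+it)-v(E+it)|}N\le\frac{\|D\|_2}{t\sqrt N}+\frac1N\sum_{n=1}^{N-1}\Big|\log\frac{|\tilde a_n|}{a_n}\Big|,
\end{equation}
and the RHS tends to zero in mean. Hence $\liminf\Ex N_{\rm g}/N\ge\int_F\gamma(E+it)/(\pi t)\,dE$. We conclude by letting $t\downarrow0$ and using \eqref{eq:normal} and Fatou's lemma.
\end{proof}

\subsection{Entropy in Spectral Coordinates}

Let $q_i$ and $q_i'$ be the moduli of the first and last components of the normalized eigenvector of $\tilde J$ with eigenvalue $\lambda_i$. The residue at $\lambda_i$ of the $(1,N)$ entry of the resolvent gives
\begin{equation}
q_i\ge q_iq_i'=\frac{\prod_n|\tilde a_n|}{\prod_{j\ne i}|\lambda_i-\lambda_j|}\ge e^{-\tilde v(\lambda_i)}. \label{eq:q}
\end{equation}

The $N\times N$ Jacobi matrices with positive off-diagonal entries are in bijection with the pairs $(\lambda,q)$, where $\lambda$ is increasing and $q$ lies in the positive part of the unit sphere. Under this bijection
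\begin{equation}
da\,db=\frac{\prod_na_n}{\prod_iq_i}\,d\lambda\,dq,
\end{equation}
where $dq$ is surface measure \cite{de}. In the coordinates $t_i=\log(q_i/q_N)$, $i<N$, we have $dq/\prod_iq_i=dt$. The signs of the $\tilde a_n$ contribute at most $N\log2$ to the differential entropy $h(\tilde J)$, and $\Ex\log|\tilde a_n|\le C$. Therefore
\begin{equation}
h(\tilde J)\le h(\lambda)+h(t)+CN. \label{eq:hsplit}
\end{equation}
A uniformly random permutation of the eigenvalues has entropy $h(\lambda)+\log N!$ and second moment at most $CN$. It follows that
\begin{equation}
h(\lambda)\le-N\log N+CN. \label{eq:hlambda}
\end{equation}

To bound $h(t)$, put $Y_i=-\log q_i+U'$ for $i=1,\dots,N$, with a single independent $U'$ uniform on $[0,1]$. The map $(t,U')\mapsto Y$ is injective and has unit Jacobian, so $h(t)=h(Y)$. Comparing each $Y_i$ with the probability density $(1+x)^{-1}(1+\log(1+x))^{-2}$ on $[0,\infty)$ yields
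\begin{equation}
h(t)\le\sum_{i=1}^N\Ex\Big[\log(1+Y_i)+2\log\big(1+\log(1+Y_i)\big)\Big].
\end{equation}
By \eqref{eq:q}, at least $N_{\rm g}$ of the $Y_i$ are at most $1+\log^7N$. All of them are at most
\begin{equation}
V\triangleq1+N\log(1+2\|\tilde J\|)+\sum_{n=1}^{N-1}\big|\log|\tilde a_n|\big|+\log\frac1\eta,
\end{equation}
and $\Ex V\le CN$. Using $\log(1+V)\le\log N+\log(1+V/N)$ and Jensen's inequality, we find
\begin{equation}
h(t)\le(N-\Ex N_{\rm g})\log N+CN\log\log N. \label{eq:ht}
\end{equation}
Combining \eqref{eq:hsplit}, \eqref{eq:hlambda} and \eqref{eq:ht} with Lemma~\ref{lem:count} gives
\begin{equation}
h(\tilde J)\le-\big(k(F)-o(1)\big)N\log N. \label{eq:hJ}
\end{equation}

\subsection{The Information Dimension}

By \eqref{eq:logdet},
\begin{equation}
h(\tilde J\mid J)=\frac{2N-1}2\log\frac{2\pi e}N-\frac12\Ex\log\det A\ge-\Big(1+\frac\delta2\Big)N\log N-CN .
\end{equation}
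Together with \eqref{eq:hJ}, this bounds the mutual information by
\begin{equation}
I(J;\tilde J)\le\Big(1-k(F)+\frac\delta2+o(1)\Big)N\log N .
\end{equation}
Now take $N=m^2$, and let $\lfloor mJ_N\rfloor$ denote entrywise quantization. The entries of $\lfloor mJ_N\rfloor-\lfloor m\tilde J\rfloor$ are integers with bounded second moments, so $H(\lfloor mJ_N\rfloor\mid\tilde J)\le CN$. The entropy rate of a stationary process is at most the entropy per symbol of any block. Hence
\begin{equation}
(N-1)H_m\le H(\lfloor mJ_N\rfloor)\le I(J;\tilde J)+CN.
\end{equation}
Since $\log N=2\log m$, we obtain
\begin{equation}
\overline d(J)\le2\big(1-k(F)\big)+\delta\le2\big(1-\kappa(J)\big)+3\delta .
\end{equation}
Theorem~\ref{th:upper} follows on letting $\delta\downarrow0$.

\section{Proof of Theorem \ref{th:lower}}
\label{sec:proof2}

We eliminate the free sites from the eigenvalue equation, choose the control coefficients by a contraction argument, and count the resulting states.

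\subsection{Elimination of the Free Sites}

List the control sites as $\dots<n_0\le0<n_1<\cdots$, and let $s_j=n_{j+1}-n_j-1$. Let $T_j$ be the $s_j\times s_j$ restriction of $J$ to the sites strictly between $n_j$ and $n_{j+1}$. By \eqref{eq:free}, its spectrum lies in $[\Lambda/2,2\Lambda]$ for large $\Lambda$. For $|z|\le4$ define
\begin{align}
\hat a_j&=\frac{\det T_j}{\prod_{n_j<n<n_{j+1}}a_n}, &
\tau_j(z)&=\frac{\det T_j}{\det(T_j-z)},\\
l_j(z)&=\hat a_j^2\,(T_j-z)^{-1}_{1,1}, &
r_j(z)&=a_{n_{j+1}-1}^2\,(T_j-z)^{-1}_{s_j,s_j}.
\end{align}
If $s_j=0$, we set $\hat a_j=\tau_j=1$ and $l_j=r_j=0$. These quantities involve only free coefficients. Up to factors depending on $S$, the number $\hat a_j$ equals $\Lambda^{s_j/(s_j+1)}$, and $\|(T_j-z)^{-1}-T_j^{-1}\|=O(\Lambda^{-2})$. Therefore
\begin{equation}
|\tau_j(z)-1|+|l_j(z)-l_j(0)|+|r_j(z)-r_j(0)|\le\theta,\qquad|z|\le4, \label{eq:theta}
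\end{equation}
for a deterministic $\theta$ that tends to zero as $\Lambda\to\infty$.

We parametrize the control coefficients by small real numbers $\alpha_j,\beta_j$:
\begin{equation}
a_{n_j}=(1+\alpha_j)\hat a_j,\qquad b_{n_j}=\beta_j+(1+\alpha_j)^2l_j(0)+r_{j-1}(0).
\end{equation}
Solving for $\psi$ on the free sites, we see that $J\psi=z\psi$ is equivalent to
\begin{equation}
(1+\alpha_j)\tau_j\varphi_{j+1}+(1+\alpha_{j-1})\tau_{j-1}\varphi_{j-1}+(\beta_j+w_j-z)\varphi_j=0, \label{eq:reduced}
\end{equation}
where
\begin{equation}
w_j(z)=(1+\alpha_j)^2\big(l_j(0)-l_j(z)\big)+r_{j-1}(0)-r_{j-1}(z).
\end{equation}
Here $\varphi_j=\pm\psi_{n_j}$, with signs chosen to absorb the factors $(-1)^{s_j}$.

\subsection{Choice of the Control Coefficients}

Put $z=\zeta+\zeta^{-1}$. We look for a solution of \eqref{eq:reduced} with $\varphi_{j+1}/\varphi_j=\zeta(1+x_j(\zeta))$. Let $\mathcal W$ be the Banach algebra of sequences of Laurent series $x_j=\sum_px_{j,p}\zeta^p$ with real coefficients, with the norm
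\begin{equation}
\|x\|=\sum_{p\in\Z}2^{|p|}\sup_j|x_{j,p}|.
\end{equation}
We have $|z|\le4$ for $1/3\le|\zeta|\le3$. By Cauchy's estimates, the three differences in \eqref{eq:theta} therefore have norm at most $5\theta$. Equation \eqref{eq:reduced} becomes
\begin{equation}
(1+\alpha_j)\tau_j\zeta(1+x_j)+\frac{(1+\alpha_{j-1})\tau_{j-1}}{\zeta(1+x_{j-1})}+\beta_j+w_j-\zeta-\zeta^{-1}=0.
\end{equation}
This has the form $\mathcal L(x,\alpha,\beta)=\mathcal N(x,\alpha)$ on $\mathcal W\times\ell^\infty\times\ell^\infty$, where
\begin{equation}
\mathcal L(x,\alpha,\beta)_j=\zeta x_j-\zeta^{-1}x_{j-1}+\zeta\alpha_j+\zeta^{-1}\alpha_{j-1}+\beta_j .
\end{equation}
The remainder satisfies $\|\mathcal N(0,0)\|=O(\theta)$, and its Lipschitz constant on the ball of radius $r\le1/2$ is $O(\theta+r)$.

The operator $\mathcal L$ has a bounded right inverse that commutes with the shift in $j$. To solve $\mathcal L(x,\alpha,\beta)=y$, set for $p\ge1$
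\begin{equation}
x_{j,p}=\sum_{i\ge0}y_{j-i,\,p+1+2i},\qquad x_{j,-p}=-\sum_{i\ge0}y_{j+1+i,\,-p-1-2i}.
\end{equation}
This matches the coefficients of $\zeta^p$ for $|p|\ge2$. The remaining three coefficients are matched by
\begin{align}
\beta_j&=y_{j,0}-x_{j,-1}+x_{j-1,1},\\
\alpha_j+x_{j,0}&=y_{j,1}+x_{j-1,2},\\
\alpha_j-x_{j,0}&=y_{j+1,-1}-x_{j+1,-2}.
\end{align}
Boundedness follows from the geometric weights in the norm.

For a small fixed $r\le1/2$ and large $\Lambda$, the composition of this right inverse with $\mathcal N$ is thus a contraction of the ball of radius $r$. Its fixed point is the limit of the iterates starting from zero, so it is a measurable, shift-covariant function of the control set and the free coefficients. The product of an ergodic process with an independent i.i.d.\ process is ergodic. Hence $J$ is an ergodic Jacobi matrix in the sense of Section~\ref{sec:model}.

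\subsection{The Spectrum and the Dimension}

Let $\zeta=e^{i\omega}$ with $0<\omega<\pi$, and normalize $\varphi_0=1$. Since $|\sin((p+1)\omega)|\le2^{|p|}\sin\omega$ and $\|x\|\le1/2$,
\begin{equation}
\tfrac12\sin\omega\le\im(\varphi_{j+1}/\varphi_j)\le\tfrac32\sin\omega .
\end{equation}
The Wronskian $(1+\alpha_j)\tau_j|\varphi_j|^2\im(\varphi_{j+1}/\varphi_j)$ does not depend on $j$ and is nonzero. It follows that $\psi$ and $\bar\psi$ are bounded and linearly independent. Thus all solutions are bounded at every energy in $(-2,2)$, and none is subordinate. By subordinacy theory \cite{kp}, \cite[Ch.~3]{teschl}, this interval belongs to the spectrum and the spectrum in it is purely a.c.

As $\omega$ goes from $0$ to $\pi$, the argument of each ratio $\varphi_{j+1}/\varphi_j$ moves continuously from $0$ to $\pi$. Hence $\im\varphi_p$ vanishes for at least $p-1$ values of $\omega$. For each of them, $\im\psi$ is a nonzero solution that vanishes at $n_0$ and $n_p$. The restriction of $J$ to $\{n_0+1,\dots,n_p-1\}$ therefore has at least $p-1$ eigenvalues in $(-2,2)$. Since $p/(n_p-n_0)\to\kappa$ and $k$ has no atoms, we obtain $\kappa(J)\ge k((-2,2))\ge\kappa$.

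Given the control set, the free coefficients are independent and uniform on intervals of length at least one. Hence $H_m\ge2(1-\kappa)\log m$. By Theorem~\ref{th:upper},
\begin{equation}
2(1-\kappa)\le\underline d(J)\le\overline d(J)\le2\big(1-\kappa(J)\big)\le2(1-\kappa).
\end{equation}
Equality holds throughout, and Theorem~\ref{th:lower} follows.

\section{Conclusion}
\label{sec:concl}

We have shown that each a.c.\ state of an ergodic Jacobi matrix removes two real degrees of freedom from its coefficients, and that it need not remove more. In particular, the coefficients of an operator with purely a.c.\ spectrum have information dimension rate zero, even though they may fail to be almost periodic. The upper bound holds for arbitrary a.c.\ spectra, and it is attained by operators whose a.c.\ states fill a single band. The exact trade-off for discrete Schr\"odinger operators remains open.

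\appendices

\section{Proof of Lemma \ref{lem:dos}}
\label{app:dos}

Put $f(E)=\im m_+(E+i0)$ and $g(E)=\Ex[1/f(E)]$. By \eqref{eq:kotani}, it suffices to consider a set $F_0\subset\cZ$ on which $g$ is bounded. Let $\mathcal P_y$ be the Poisson kernel. We have $\im m_+(E+iy)\ge\mathcal P_y*(1_{F_0}f)(E)$, so the Cauchy--Schwarz inequality gives
\begin{equation}
\Ex\frac1{\im m_+(E+iy)}\le\frac{\mathcal P_y*(1_{F_0}g)(E)}{\big(\mathcal P_y*1_{F_0}(E)\big)^2}.
\end{equation}
For almost every $E\in F_0$, the RHS tends to $g(E)$ as $y\downarrow0$. By the lemmas of Fatou and Scheff\'e, $1/\im m_+(E+iy)$ then converges in mean to $1/f(E)$. The Schur complement formula gives $|G(z)_{0,0}|\le1/(a_0^2\im m_+(z))$, so $\im G(E+iy)_{0,0}$ converges in mean to $\pi\rho_0(E)$. Its expectation equals $\pi\mathcal P_y*k(E)$, which tends to $\pi k'(E)$ almost everywhere. This proves the first assertion. The second follows because $\rho_0$ vanishes outside $\cZ$.

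\section{Proof of Lemma \ref{lem:shape}}
\label{app:shape}

We build $A$ from one quadratic form for each energy scale. We then show that passing to the next scale increases $\log\det A$ by only a small fraction of the trivial bound. Let $K,M\ge2$ be integers, to be chosen later. In this appendix, $C$ denotes constants that depend only on $F$ and on the law of $J$.

\subsection{The Quadratic Forms}

For $j\ge0$ let $\eta_j=M^{-j}$, and let $\cI_j$ be the family of intervals $[l\eta_j,(l+1)\eta_j)$, $l\in\Z$, that meet $F$. For $I\in\cI_j$ with midpoint $x_I$, put
\begin{equation}
z_I=x_I+i\eta_j,\qquad p_I(x)=\frac{\eta_j^2}{|x-z_I|^2},\qquad P_I=p_I(J).
\end{equation}
Then $p_I\le1$ and $\sum_{I\in\cI_j}p_I\le C$. If $I'\in\cI_{j+l}$ is contained in $I\in\cI_j$, then $|x-z_I|^2\le2|x-z_{I'}|^2+4\eta_j^2$. This gives
\begin{equation}
p_{I'}\le p_I\big(2M^{-2l}+4p_{I'}\big),\qquad\text{and hence}\qquad\sum_{I'\in\cI_{j+l},\,I'\subset I}p_{I'}\le Cp_I. \label{eq:p}
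\end{equation}
Define quadratic forms on $\cD$ by
\begin{equation}
Q_j(D)=\frac1{\eta_j}\sum_{I\in\cI_j}\Tr(P_IDP_ID),\qquad
\langle D,A_jD\rangle=\langle D,D\rangle+\sum_{i=0}^jQ_i(D).
\end{equation}
For bounded $f$ and $g$, we have $\Tr(f(J)Dg(J)D)=\int f(x)g(y)\,d\sigma_D(x,y)$, where $\sigma_D$ is a positive measure of mass $\|D\|_2^2$. Pointwise inequalities between kernels therefore carry over to the forms. In particular, $Q_j(D)\le C\eta_j^{-1}\langle D,D\rangle$.

Let $j_*$ be the least $j$ with $KM^j>N$. We take $A=A_{j_*}$ and $\eta=\eta_{j_*}$, so that $K/(MN)\le\eta<K/N$.

We first verify \eqref{eq:hs}. For $E\in F$, let $I_j(E)\in\cI_j$ be the interval containing $E$. For $x$ in the spectrum of $J$,
\begin{equation}
\frac1{|x-E-i\eta|}\le CM^2\sum_{j=0}^{j_*}\frac{p_{I_j(E)}(x)}{\eta_j},
\end{equation}
as one sees by keeping only the least $j$ with $\eta_j\le|x-E-i\eta|$. For $i\le j$, \eqref{eq:p} gives
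\begin{equation}
\int_F\frac{\Tr(P_{I_i(E)}DP_{I_j(E)}D)}{\eta_i\eta_j}\,dE
\le\frac1{\eta_i}\sum_{I\in\cI_i}\ \sum_{I'\in\cI_j,\,I'\subset I}\Tr(P_IDP_{I'}D)\le CQ_i(D).
\end{equation}
Thus the integral in \eqref{eq:hs} is at most $CM^4(j_*+1)\langle D,AD\rangle$, as required.

It remains to prove \eqref{eq:logdet}. Fix $j<j_*$. From now on, $I$ ranges over $\cI_j$, and $I'$ ranges over the members of $\cI_{j+1}$ contained in $I$. Put $X_I=G(z_I)DG(z_I)^*$. Then $Q_j(D)=\eta_j^3\sum_I\|X_I\|_2^2$. By \eqref{eq:p},
\begin{equation}
M\sum_{I'}p_{I'}(x)p_{I'}(y)\le p_I(x)p_I(y)\Big(C+16M\sum_{I'}p_{I'}(x)p_{I'}(y)\Big).
\end{equation}
Consequently
\begin{equation}
Q_{j+1}\le CQ_j+16MR,\qquad R(D)\triangleq\eta_j^3\sum_{I,I'}\big\|P_{I'}^{1/2}X_IP_{I'}^{1/2}\big\|_2^2\le CQ_j(D). \label{eq:step}
\end{equation}

\subsection{A Subspace of Small Codimension}

Let $\ell=K/\eta_j\le N$. Partition $\{1,\dots,N\}$ into intervals, called \emph{segments}, with lengths between $\ell$ and $2\ell$. For a set $B$ of sites, write $\mu_B=\sum_{n\in B}\mu_n$. For each $I$, cut every segment greedily into intervals $B$, called \emph{blocks}, such that $\int p_I\,d\mu_B\le K$. A single site contributes at most one to this integral, so the integral exceeds $K-1$ for all blocks but the last of each segment. Since $\cI_j$ has at most $C/\eta_j$ members, the number of pairs $(I,B)$ is at most $CN/K$.

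Fix $I$ and write $G=G(z_I)$. Let $\psi^\pm$ be the solutions of $J\psi=z_I\psi$ that are square-summable at $\pm\infty$, normalized so that $G_{n,n'}=\psi^-_n\psi^+_{n'}$ for $n\le n'$. Let $D_B$ be the restriction of $D$ to $B\times B$. For every pair $(I,B)$ we impose the following linear conditions on $D$:
\begin{enumerate}
\item the entry of $D$ that joins $B$ to the next block is zero;
\item $f^{\mathsf T}D_B\,g=0$ for all $f,g\in\{\re\psi^-,\im\psi^-,\re\psi^+,\im\psi^+\}$.
\end{enumerate}
There are at most eleven conditions per pair, so they define a subspace $\cD_0$ of codimension at most $CN/K$.

Let $D\in\cD_0$. Then $X_I=\sum_BX_{I,B}$, where $X_{I,B}=GD_BG^*$. These summands have two properties.

First, they are mutually orthogonal. To see this, let $B$ lie to the left of $B'$, and put $\Gamma=G^*G=(\im G)/\eta_j$. For $n'\in B'$, the function $n\mapsto\Gamma_{n,n'}$ agrees on $B$ with a linear combination of $\re\psi^-$ and $\im\psi^-$. By condition 2), $\Gamma D_B\Gamma$ vanishes on $B'\times B'$. Hence $\Tr(X_{I,B}X_{I,B'})=\Tr(\Gamma D_B\Gamma D_{B'})=0$.

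Second, let $e_-$ be the normalized restriction of $\psi^-$ to the sites on the left of $B$, and let $e_+$ be the normalized restriction of $\psi^+$ to the sites on the right of $B$. Then $G$ maps $\ell^2(B)$ into the span of $\ell^2(B)$, $e_-$ and $e_+$. By condition 2), an entry of $X_{I,B}$ vanishes if both of its indices lie outside $B$. Hence $X_{I,B}$ lies in the space $\mathcal S_{I,B}$ with orthonormal basis
\begin{equation}
\delta_n\delta_{n'}^*,\qquad e_\pm\delta_n^*,\qquad\delta_ne_\pm^*,\qquad n,n'\in B. \label{eq:basis}
\end{equation}

Equip $\cD_0$ with the inner product defined by $A_j$. By the first property, the map $D\mapsto(\eta_j^{3/2}X_{I,B})_{I,B}$ is a contraction into the external direct sum of the spaces $\mathcal S_{I,B}$. Under this map, $R$ is the pull-back of the non-negative form
\begin{equation}
(Y_{I,B})\mapsto\sum_{I,I'}\Big\|P_{I'}^{1/2}\Big(\sum_BY_{I,B}\Big)P_{I'}^{1/2}\Big\|_2^2 .
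\end{equation}
In the basis \eqref{eq:basis}, the trace of this form is
\begin{equation}
\tau=\sum_{I,B,I'}s\,(s+2w),\qquad s=\int p_{I'}\,d\mu_B,\qquad w=\sum_\pm\langle e_\pm,P_{I'}e_\pm\rangle. \label{eq:tau}
\end{equation}
The trace of $R$ on $\cD_0$, relative to $A_j$, is therefore at most $2\tau$. The factor two accounts for regarding a complex space as a real one.

\subsection{The Trace Estimate}

We now use absolute continuity. For a segment $\Delta$ with $\#\Delta$ sites, let $\nu_\Delta$ be the positive part of the measure $\mu_\Delta-\#\Delta\,k'1_F\,dE$, and put $\vartheta=d\nu_\Delta/d\mu_\Delta\in[0,1]$. For a block $B\subset\Delta$, the measure $(1-\vartheta)\mu_B\le\mu_\Delta-\nu_\Delta$ has density at most $C\ell$. Since $\int p_{I'}\,dx=\pi\eta_{j+1}$, we get
\begin{equation}
s\le\frac{CK}M+\int p_{I'}\,\vartheta\,d\mu_B .
\end{equation}
By \eqref{eq:p} we have $s\le6K$, and clearly $w\le2$. Moreover, the sums of $s$ and of $w$ over all triples $(I,B,I')$ are at most $CN$. Inserting these bounds into \eqref{eq:tau} gives
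\begin{equation}
\tau\le\frac{CK}MN+CK\sum_\Delta\int\Pi_j\,d\nu_\Delta,\qquad\Pi_j\triangleq\sum_{I'\in\cI_{j+1}}p_{I'}\le C .
\end{equation}
Outside $F$ we have $\nu_\Delta=\mu_\Delta$, and on $F$ the measures $\mu_n$ are absolutely continuous. Hence
\begin{equation}
\frac1{\#\Delta}\Ex\int\Pi_j\,d\nu_\Delta\le\int_{\R\setminus F}\Pi_j\,dk
+C\int_F\Ex\Big|\frac1{\#\Delta}\sum_{n\in\Delta}\rho_n(E)-k'(E)\Big|\,dE .
\end{equation}
As $j\to\infty$, the first term tends to zero, because $F$ is closed and so $\Pi_j\to0$ pointwise outside $F$. The second term tends to zero by Lemma~\ref{lem:dos}, the mean ergodic theorem and dominated convergence, because $\#\Delta\ge KM^j$. Thus there is $j_0$, depending on $K$ and $M$ but not on $N$, such that
\begin{equation}
\Ex\tau\le\frac{CK}MN,\qquad j_0\le j<j_*. \label{eq:Etau}
\end{equation}

\subsection{The Determinant}

By \eqref{eq:step}, all eigenvalues of $A_{j+1}$ relative to $A_j$ are at most $CM$. After restriction to $\cD_0$, the sum of the relative eigenvalues is at most $CN+32M\tau$. Cauchy's interlacing theorem and the concavity of the logarithm then give
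\begin{equation}
\log\det A_{j+1}-\log\det A_j\le\frac{CN}K\log(CM)+2N\log\Big(C+\frac{CM\tau}N\Big).
\end{equation}
For $j_0\le j<j_*$, by \eqref{eq:Etau} and Jensen's inequality, the expectation of the RHS is at most
\begin{equation}
N\Big(\frac CK\log(CM)+2\log(CK)\Big).
\end{equation}
We choose first $K$ and then $M$ so large that this is at most $\delta N\log M$. Since $\log\det A_{j_0}=O(N)$ and $j_*\log M\le\log N+\log M$, summation over $j$ yields \eqref{eq:logdet}.

\end{document}
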